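\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\def\C{{\cal C}}
\def\E{{\cal E}}
\def\M{{\cal M}}
\def\Q{{\cal Q}}
\def\V{{\cal V}}
\def\W{{\cal W}}
\def\Z{{\cal Z}}
\def\Co{\mathbb{C}}
\def\kk{\mathfrak{k}}
\def\Ad{{\rm Ad}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Mor{{\rm Mor}}
\def\Num{{\rm Num}}
\def\Pol{{\rm Pol}}
\def\Tr{{\rm Tr}}
\def\tr{{\rm tr}}
\def\ch{{\rm ch}}
\def\wt{{\rm wt}\,}
\def\pf{\noindent{\it Proof}. }
\def\qed{\hskip5pt\vrule height4pt width4pt depth0pt\par\medskip}

\begin{document}
\title{The Vogan Picture of Quantum Symmetric Spaces\\ from Trace Class Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We classify the connected ribbon twist--braided module $C^*$--categories over the $q$--deformation of a compact simply connected Lie group $U$, for every $0<q<1$. Once a simple object is chosen, they correspond to the conjugacy classes of pairs made of an involution of $U$ and an irreducible unitary representation of its fixed Lie algebra. The quantum homogeneous space of such a category has a representation in which a $q$--commuting element is of trace class, and we recover the whole category from it. This gives all the unitary highest weight representations of the twisted reflection equation algebras, with their characters and fusion rules. It follows that the categories built from Vogan diagrams reproduce those of Letzter's coisotropic subgroups and of the cyclotomic KZ equations, as conjectured by De Commer, Neshveyev, Tuset and Yamashita.
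\end{abstract}

\section{Introduction}
Beginning with the spheres of Podle\'s, compact symmetric spaces $U/K$ have been a main source of homogeneous spaces for the quantum groups $U_q$. The subgroup $K$ is seldom a quantum subgroup, and the way it can be deformed depends on its position in its conjugacy class. In the Satake position, where it meets the maximal torus as little as possible, it is coisotropic \cite{FL} and is quantized by Letzter's coideals \cite{Le1}. In the Vogan position, where the intersection is as large as possible, it need not be coisotropic, but the involution which defines it extends to $U_q$.

In \cite{DCNTY1} three module $C^*$--categories were attached to $U/K$. The first comes from the cyclotomic KZ equations, the second from the Satake position and the third from the Vogan position. The objects of the third are unitary highest weight modules, in general infinite dimensional. All three carry a ribbon twist--braid in the sense of \cite{Br}. Their equivalence is Conjecture 4.1 of \cite{DCNTY1}, proved there in rank one. The first two were later compared over formal power series in \cite{DCNTY2}, where the comparison with the Vogan picture is listed as an open problem.

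Several partial results are known. De Commer and Matassa \cite{DCM} mapped a twisted reflection equation algebra to each quantum symmetric space, and proved surjectivity outside the types EIII, EIV, EVI, EVII and EIX. De Commer \cite{DC} determined the von Neumann algebra and the invariant state attached to a highest weight module which is assumed to be unitary. For Hermitian matrices the unitary highest weights were found by De Commer and Moore \cite{DCMo}. For conjugacy classes of classical groups Mudrov \cite{Mu} described quantum vector bundles by means of highest weight modules. Two things were missing in general. One has to know which highest weights are unitary, and one has to show that these modules have no more intertwiners than the vector bundles they should describe.

In this paper we settle both points. Part of our argument resembles the method with which Bonechi, Ciccoli and Tarlini \cite{BCT} studied the instanton bundle. They conjugate the structure group into coisotropic position and obtain a quantum 4--sphere as an algebra of coinvariants. One of its generators $q$--commutes with the others. This forces the existence of a vacuum vector and yields a trace class representation, attached to the open symplectic leaf, whose trace detects the instanton bundle. We show that for a quantum symmetric space the analogous representation is an object of the Vogan category, and that it determines all the equivariant vector bundles together with their morphisms.

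The argument uses only the twist--braid, so that it gives a classification. We first construct the vacuum and the trace class operators (Proposition \ref{irreps}). Comparing their traces with the invariant state, we find that the highest weight must be that of a unitary representation of $\kk={\rm Lie}\,K$, and we obtain the character and the fusion rules (Proposition \ref{character}). We then prove that every intertwiner comes from the twist--braid (Proposition \ref{full}), and deduce that every connected twist--braided module $C^*$--category is a component of a Vogan category (Proposition \ref{universal}). Applied to the KZ category, this shows that all the candidate weights are unitary (Proposition \ref{kz}). Applied to the coisotropic subgroups, it gives their conjectured Vogan description and removes the five exceptions of \cite{DCM} (Proposition \ref{coideal}). The resulting classification is Proposition \ref{main}.

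Some of the tools are borrowed. The link between braided module categories and reflection equation algebras is from \cite{DKM,BBJ}. The use of weighted traces and twining characters to compute the invariant state is from \cite{DC}. We label intertwiners by expectation values as in \cite{EV}, and our proof of fullness is modelled on translation in category ${\cal O}$ \cite{BG}.

\section{Quantum Homogeneous Spaces and Twist--Braids}
Let $U$ be compact, connected and simply connected, with maximal torus $T$, weight lattice $P$, root lattice $Q$ and Weyl group $\W$. Let $\rho$ be the half sum of the positive roots, and let short roots have square length $2$. We regard elements of $T$ as characters of $P$. Fix $0<q<1$. For a real weight $\gamma$ we write $q^\gamma$ for the character $\omega\mapsto q^{(\gamma,\omega)}$ and for the operator it defines on weight vectors.

Let $\C$ be the category of finite dimensional unitary representations $V$ of $U_q$, with matrices $u^V\in\Pol(U_q)\otimes\End V$ (see \cite{NT1}). For $\lambda\in P^+$ we denote by $V_\lambda$ the irreducible one with highest vector $v_\lambda$, and by $V_{-\lambda}$ the one with lowest vector $v_{-\lambda}$. We shall use the following fact \cite[\S23.3]{Lu}.
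\begin{itemize}
\item[$(*)$] If $v\in V$ has weight $\mu-\lambda$, with $\lambda,\mu$ sufficiently dominant, then $v$ is the image of $v_\mu\otimes v_{-\lambda}$, and also of $v_{-\lambda}\otimes v_\mu$, under an intertwiner.
\end{itemize}
We take the $R$--matrix $R=\sum r'\otimes r''$ in the form $\Q(1+\cdots)$. Here $\Q=q^{({\rm wt},{\rm wt})}$, and the omitted terms raise the weight in the first leg and lower it in the second. If $q^C$ acts on $V_\lambda$ by $q^{(\lambda,\lambda+2\rho)}$, then
\begin{equation}\label{R}
R^*=R_{21},\qquad R_{21}R=\Delta(q^C)(q^{-C}\otimes q^{-C}),\qquad \sum S(r'')r'=q^{2\rho}q^{-C}.
\end{equation}
The quantum trace $\tr_V=\Tr(q^{2\rho}\,\cdot\,)$ is invariant under conjugation by $u^V$.

A {\it quantum homogeneous space} is the algebraic core $A$ of an ergodic action of $U_q$ on a unital $C^*$--algebra. It has a left coaction $\delta$ and a unique invariant state $h$, which is faithful on $A$. By \cite{DY} these algebras correspond to pairs $(\M,X)$, where $\M$ is a semisimple right module $C^*$--category over $\C$ and $X$ is a simple object. The category is required to be {\it connected}: every object is a summand of some $X\odot V$. The correspondence is
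$$
\Mor(X\odot V,X\odot W)=\{F\in A\otimes\Hom(V,W)\ |\ \delta(F)=u^WF(u^V)^*\}.
$$
The entries $F(\xi,\eta)=\langle\xi,F\eta\rangle$ span $A$, which is graded by $\deg F(\xi,\eta)=\wt\eta-\wt\xi$. We call $(\rho,\deg x)$ the {\it height} of a homogeneous element $x$, and $(\rho,\wt v)$ the height of a weight vector $v$.

Quantum coisotropic subgroups give examples. Let $B$ be a right coideal $*$--subalgebra of the quantized enveloping algebra. Restriction to $B$ defines a quotient of $\Pol(U_q)$ which is a coalgebra and a module, and its coinvariants form a quantum homogeneous space. The morphisms are the matrices $u^Wt(u^V)^*$ with $t\in\Hom_B(V,W)$.

Let $\tau$ be a diagram automorphism with $\tau^2=1$. It acts on $\C$, and we put $R^\tau=({\rm id}\otimes\tau)R$. A {\it twist--braid} on $\M$ is a natural family of isomorphisms $\E_{M,V}:M\odot\tau V\to M\odot V$ such that
\begin{equation}\label{braid}
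\E_{M\odot V,W}=R_{21}(\E_{M,W})_2R^\tau_{12},\qquad \E_{M,V\otimes W}=\E_{M\odot V,W}\,(\E_{M,V})_1,
\end{equation}
where the legs $1,2$ refer to $V,W$. This is the ribbon $\tau$--braid of \cite{DCNTY1}; inverting it passes to the convention with the reverse braiding. As in that paper, twist--braids which differ by a central element of $U$ are considered equivalent.

\begin{proposition}\label{unique}
Two twist--braids on a connected $\M$ differ by a central element of $U$. In particular $\E_{M,\tau V}^*=c\,\E_{M,V}$ for a central $c$.
\end{proposition}
\pf The ratio $D=\E'\E^{-1}$ is natural and satisfies $D_{M\odot V,W}=R_{21}(D_{M,W})_2R_{21}^{-1}$. Let $W$ be irreducible. By duality we regard $D_{M,W}$ as a morphism $M\to M\odot(W\otimes W^*)$, and we project it on a summand $V_{-\lambda}$. We get natural morphisms $f_M$ with $f_{X\odot V}=R_{21}(f_X)_2$. Thus $F_1(f_X)_2=R_{21}(f_X)_2F_1$ for every $F:X\to X\odot V$.

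Let $b$ be the entry of $f_X$ along $v_{-\lambda}$; it has degree $\lambda$. The last equation gives $xb=q^{(\lambda,\deg x)}bx$ for all homogeneous $x\in A$. Taking $x=b^*$ and comparing norms, we see that $b=0$ if $\lambda\ne0$. Then $f_X=0$, because $V_{-\lambda}$ is irreducible. Hence $D_{X,W}$ is a scalar. By (\ref{braid}) these scalars are multiplicative, so they form a character of $P/Q$. Finally $\E^*_{M,\tau V}$ is a twist--braid because $R^*=R_{21}$. \qed

\section{The Classical Symmetric Pairs}
We collect here the classical facts we need (see \cite{He,St}). Let $E$ be the real span of $P^\tau$, let $\bar\mu=(\mu+\tau\mu)/2\in E$, and let $\bar Q^+$ be the monoid generated by the $\bar\alpha$ with $\alpha>0$. The group $\W^\tau$ is a reflection group on $E$; we denote its sign character by $\varepsilon$.

If $z\in T$ and $z\tau(z)$ is central, then $\nu=\Ad(z)\tau$ is an involution; we allow $\nu={\rm id}$. Every involution in the inner class of $\tau$ is conjugate to one in this {\it Vogan position}. Two elements of $T$ agree on $P^\tau$ exactly when they differ by some $t\tau(t)^{-1}$.

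The group $K=U^\nu$ is connected, with maximal torus $T^\tau$, and a weight $\mu$ restricts to $\bar\mu$. Its Weyl group $\W_K$ is the stabilizer of $z|_{P^\tau}$ in $\W^\tau$. Its positive roots are among the $\bar\alpha$ with $\alpha>0$, and they are primitive in the lattice $\bar Q$. Indeed the only imprimitive $\bar\alpha$ are roots of the form $\gamma+\tau\gamma$, and $\nu$ changes the sign of their root vectors $[e_\gamma,\nu e_\gamma]$. We put
$$
E_z^+=\{\Lambda\in E\ |\ (\Lambda,\beta^\vee)\in\mathbb{Z}_{>0}\hbox{ for every positive root $\beta$ of }K\}.
$$
The finite dimensional irreducible unitary representations of $\kk$ are the $N_\Lambda$, $\Lambda\in E_z^+$, of highest weight $\Lambda-\rho_K$. By conjugacy of maximal tori, $(\nu,N_\Lambda)$ and $(\nu',N_{\Lambda'})$ are conjugate under $U$ if and only if
\begin{equation}\label{conj}
\Lambda'=w\Lambda,\qquad z'=c_0\,w(z)\ \hbox{ on }P^\tau,
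\end{equation}
for some $w\in\W^\tau$ and some central $c_0$.

For dominant $\lambda\in P^\tau$ let $g_{\pm\lambda}:V_{\pm\lambda}\to\tau V_{\pm\lambda}$ be the intertwiner fixing $v_{\pm\lambda}$. The traces of $g_\lambda$ on the weight spaces are integers and do not depend on $q$. By Jantzen's theorem \cite{Ja} their generating function, the twining character, is
\begin{equation}\label{twining}
\ch_\lambda=\sum_{w\in\W^\tau}\varepsilon(w)e^{w(\lambda+\rho)}\Big/\sum_{w\in\W^\tau}\varepsilon(w)e^{w\rho}.
\end{equation}
These elements form a basis of $\Co[P^\tau]^{\W^\tau}$. For a character $\chi:P^\tau\to\Co^*$, formula (\ref{twining}) defines a function $\varphi_\chi(\mu)=\ch_{\mu-\rho}(\chi)$ on all of $P^\tau$. It is alternating under $\W^\tau$ and $\varphi_\chi(\rho)=1$. By l'H\^opital's rule it is a combination of the characters $w\chi$ with polynomial coefficients.

Conjugation carries the Vogan position to the Satake position and does not change $U/K$. It does not preserve the Poisson structure of $U$, so it cannot be used to compare the two quantizations. The problem is therefore the following.

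\medskip
{\it Is a twist--braided module $C^*$--category determined by the conjugacy class of a classical pair $(\nu,N)$, whatever position was used to construct it?}

\section{The Reflection Equation Algebra}
By (\ref{R}), (\ref{braid}) and Proposition \ref{unique}, the matrices $Z_V=q^{-C}\E_{X,V}$ commute with intertwiners and satisfy
\begin{equation}\label{Z}
Z_\Co=1,\qquad Z_{V\otimes W}=R_{12}^{-1}Z_2R_{12}^\tau Z_1,\qquad Z_{\tau V}^*=c\,Z_V.
\end{equation}
Let $\Z$ be the universal $*$--algebra generated by the entries of such a family; it depends on $\tau$ and $c$. Its first properties are standard \cite{DKM,DCM}.
\begin{itemize}
\item[i)] The map $x\otimes y\mapsto\sum r'x\otimes y\,\tau(r'')$ is inverted by replacing $r''$ with $S(r'')$. Hence the entries of $Z$ span $\Z$. Applying (\ref{Z}) to the pairing of $V$ with its dual shows that $Z_V$ is invertible.
\item[ii)] The formula $\delta(Z_V)=u^VZ_V(u^{\tau V})^*$ defines a coaction. In particular $\Z$ is graded, and $Z\mapsto tZ\tau(t)^{-1}$ is an automorphism for $t\in T$.
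\item[iii)] If $H$ is a $\Z$--module, so is $H\otimes V$, with matrix $R_{21}Z_2R_{12}^\tau$. The reflection equation, which follows from (\ref{Z}), says that $Z_V:H\otimes\tau V\to H\otimes V$ is an intertwiner. Thus $*$--representations form a module category with twist--braid $q^CZ$.
\end{itemize}

We call {\it tangle} any $F\in\Z\otimes\Hom(V,W)$ with $\delta(F)=u^WF(u^V)^*$. By i) and complete reducibility, a tangle is a sum of products $t'(Z_Y\otimes1)t$ with $t,t'$ morphisms of $\C$. It therefore defines an intertwiner $H\otimes V\to H\otimes W$, naturally in $H$, which we also call a tangle. Tangles are closed under products, adjoints and quantum traces over the last leg, and a tangle evaluated on $H\otimes Y$ is a tangle on $H$. In particular the elements
$$
C_\lambda=\tr_{V_{-\lambda}}(Z_{V_{-\lambda}}\,g_{-\lambda}),\qquad\lambda\in P^+\cap P^\tau,
$$
are central. They span the invariants of $\Z$.

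The role of the $q$--commuting generator of \cite{BCT} is played by
$$
a_\lambda=q^{|\lambda-\bar\lambda|^2}Z(v_{-\lambda},v_{-\lambda}),\qquad\lambda\in P^+.
$$
Between lowest vectors only the factor $\Q$ of $R$ contributes. So $a_\lambda$ acts on $H\otimes V$ as $a_\lambda\otimes q^{-2\bar\lambda}$, and from (\ref{Z}) and iii) we obtain
\begin{equation}\label{a}
a_{\lambda+\mu}=a_\lambda a_\mu,\qquad a_{\tau\lambda}^*=c(\lambda)^{-1}a_\lambda,\qquad a_\lambda x=q^{-2(\bar\lambda,\deg x)}x\,a_\lambda.
\end{equation}
The $a_\lambda$ are thus commuting normal elements of height $0$.

\begin{proposition}\label{state}
Let $A$ be a quantum homogeneous space which is an equivariant quotient of $\Z$. Then
\begin{equation}\label{kms}
h(xy)=q^{-2(\rho,\deg x)}h(yx)
\end{equation}
for homogeneous $x$. There is a character $\chi$ of $P^\tau$, unique up to $\W^\tau$, such that
\begin{equation}\label{moments}
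C_\lambda=\ch_\lambda(\chi),\qquad h(a_\lambda)=\ch_\lambda(\chi)/\dim_qV_\lambda\qquad(\lambda\in P^+\cap P^\tau).
\end{equation}
The quotient $A$ is determined by $\chi$, and $a_\rho\ne0$ in $A$.
\end{proposition}
\pf Let $V$ be irreducible, with an orthonormal basis of weights $\omega_i$, and let $F,G\in\Mor(X,X\odot V)$. Invariance of $h$ gives the orthogonality relations
$$
h(F_iG_j^*)=\delta_{ij}\langle G,F\rangle_1,\qquad h(G_j^*F_i)=\delta_{ij}\,q^{-2(\rho,\omega_i)}\langle G,F\rangle_2,
$$
for two inner products on this finite dimensional space. Hence $h(xy)=q^{-2(\rho,\deg x)}h(y\sigma(x))$, where $\sigma$ is equivariant and has positive eigenvalues. Since $h$ is faithful, $\sigma$ is an algebra automorphism. The morphisms of $A$ are tangles, so $q^CZ$ is a twist--braid, and $q^C\sigma(Z)$ is another one. By Proposition \ref{unique} they differ by scalars of modulus one. Thus $\sigma={\rm id}$.

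For an intertwiner $g:V\to\tau V$ consider the scalar $\tr_V(Z_Vg)$. It depends only on the twining character of $(V,g)$. It is multiplicative, because
$$
Z_{V\otimes W}(g\otimes g')=R_{12}^{-1}(Zg')_2R_{12}(Zg)_1
$$
and $\tr_W$ is invariant under conjugation by $R_{12}$. We get a character of $\Co[P^\tau]^{\W^\tau}$, which is evaluation at some $\chi$.

Next, $h(Z_V)$ is an intertwiner $\tau V\to V$. For $V=V_{-\lambda}$ it vanishes if $\tau\lambda\ne\lambda$, and otherwise it equals $C_\lambda g_{-\lambda}^{-1}/\dim_qV_\lambda$. This proves (\ref{moments}). It also shows that $\chi$ determines $h$ on $\Z$, and with it the kernel $\{x\,|\,h(x^*x)=0\}$ of $\Z\to A$. If $a_\rho=0$, the exponential polynomial $\varphi_\chi$ would vanish on a translate of the dominant cone, hence everywhere. This contradicts $\varphi_\chi(\rho)=1$. \qed

We call $\chi$ the {\it central character}, and use the same name whenever the $C_\lambda$ act as the scalars $\ch_\lambda(\chi)$.

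\section{Unitary Representations of $\Z$}
From now on a representation is a $*$--representation by bounded operators on a Hilbert space. We call it {\it regular} if $a_\rho$ is injective. By (\ref{a}) the kernel of $a_\rho$ is invariant, so an irreducible representation is regular as soon as $a_\rho\ne0$.

A {\it vacuum} is a vector killed by all elements of positive height. By (\ref{a}) such elements multiply the spectral values of $|a_\rho|$ by at least $q^{-2}$. If $r=\|a_\rho\|>0$, the spectral subspace of $|a_\rho|$ for $(q^2r,r]$ therefore consists of vacua. The orthogonal projection on the space of vacua satisfies the hypothesis of the next lemma.

\begin{lemma}\label{vacuum}
Let $p$ be an idempotent operator on a $\Z$--module $H$. Suppose that $p$ commutes with the elements of height $0$, that $xp=0$ if $x$ has positive height, and that $px=0$ if $x$ has negative height. Then the $a_\lambda$ are invertible on $pH$, so that $a_\omega$ is defined there for every $\omega\in P$. For $m\in pH$ and $v$ of weight $\omega$ we have
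\begin{equation}\label{diag}
(p\otimes1)Z(m\otimes v)=q^{-|\omega-\bar\omega|^2}a_{-\omega}m\otimes v.
\end{equation}
\end{lemma}
\pf By $(*)$ we may take $v=v_\mu\otimes v_{-\lambda}$. Put $b_\mu=q^{|\mu-\bar\mu|^2}Z(v_\mu,v_\mu)$. The other entries in the column of $v_\mu$ have positive height, so (\ref{Z}) gives
\begin{equation}\label{column}
Z(m\otimes v)=q^{-|\mu-\bar\mu|^2-(\tau\mu,\lambda)}R_{12}^{-1}Z_2(b_\mu m\otimes v_\mu\otimes v_{-\lambda}).
\end{equation}
Applying $p$ we get $q^{-|\omega-\bar\omega|^2}a_\lambda b_\mu m\otimes v$. For $\lambda=\mu$ the invariant pairing and $Z_\Co=1$ give $a_\mu b_\mu m=m$, and $a_\mu,b_\mu$ commute by (\ref{a}). \qed

We put $\Pi=\prod_{\alpha>0}(1-e^{-\bar\alpha})^{-1}$, expanded in the $e^{-\beta}$ with $\beta\in\bar Q^+$.

\begin{proposition}\label{irreps}
In an irreducible regular representation $H$ the vacua are the multiples of a unit vector $m$, and
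$$
a_\lambda m=z(\lambda)\,q^{-2(\Lambda-\rho,\lambda)}m,\qquad z\in T,\quad z\tau(z)=c,\quad\Lambda\in E.
$$
These data determine $H=H(z,\Lambda)$, whose central character is $zq^{-2\Lambda}$. The space $H$ is the orthogonal sum of subspaces $H_\beta$, $\beta\in\bar Q^+$, on which $a_\lambda$ acts by $z(\lambda)q^{-2(\Lambda-\rho-\beta,\lambda)}$. Coefficientwise we have
$$
\sum_\beta\dim H_\beta\,e^{-\beta}\le\Pi.
$$
In particular $a_\rho$ is a trace class operator.
\end{proposition}
\pf By Lemma \ref{vacuum}, $p\Z p$ lies in the commutative $C^*$--algebra generated by the $a_\lambda p$. A closed subspace $H'\subset pH$ invariant under this algebra satisfies $p\overline{\Z H'}=H'$. Hence $\dim pH=1$. The form of the eigenvalues follows from (\ref{a}). By (\ref{diag}) they determine the vector state of $m$, and they give $C_\lambda=\ch_\lambda(zq^{-2\Lambda})$.

By $(*)$ and (\ref{column}), any finite subset of $\Z m$ lies in the span of the vectors $Z(\xi,v_{-\lambda})m$ for a single $\lambda$. If $\xi$ has weight $\gamma-\lambda$, this vector belongs to $H_{\bar\gamma}$. The weight multiplicities of $V_{-\lambda}$ are bounded by Kostant's partition function, and the estimate follows. \qed

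In an arbitrary representation, a point of the joint spectrum of the $a_\lambda$ on the space of vacua defines a state through $x\mapsto pxp$. Its GNS representation is regular, and its vacua are the multiples of the cyclic vector. It is therefore one of the $H(z,\Lambda)$.

Let $H=H(z,\Lambda)$ and $H'=H(z,\Lambda')$ have vacua $m$ and $m'$. The {\it expectation value} of an intertwiner $f:H'\to H\otimes V$ is $\langle f\rangle=(m^*\otimes1)fm'\in V$. The action of the $a_\lambda$ shows that its weights $\omega$ satisfy $\bar\omega=\Lambda'-\Lambda$.

\begin{proposition}\label{tensor}
The map $f\mapsto\langle f\rangle$ is injective, and $H\otimes V$ is a finite sum of representations $H(z,\Lambda+\bar\omega)$ with $\omega$ a weight of $V$. The vector $m\otimes v_\lambda$ generates a summand $H(z,\Lambda+\bar\lambda)$ of $H\otimes V_\lambda$. For $f:H'\to H\otimes\tau W$ we have, in $W$,
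\begin{equation}\label{eigen}
\langle\E_{H,W}f\rangle=q^{|\Lambda'|^2-|\Lambda|^2}\,z^{-1}\langle f\rangle.
\end{equation}
\end{proposition}
\pf The intertwining relation gives, in $V\otimes\End W$,
$$
m^*Z_2R_{12}^\tau f_1m'=R_{21}^{-1}\,m^*f_1Z_2m'.
$$
The left side cannot raise heights in $W$, and the right side cannot lower them. So the left side equals its height preserving part $\zeta_2\Q^\tau_{12}\langle f\rangle_1$, where $\zeta=m^*Zm$ is given by (\ref{diag}). Inverting $R^\tau$ as in i) we find
\begin{equation}\label{invert}
m^*Z_2f_1m'=\sum(r'\otimes1)\,\zeta_2\Q^\tau_{12}\langle f\rangle_1\,(1\otimes\tau S(r'')).
\end{equation}
If $\langle f\rangle=0$, then $fm'$ is orthogonal to $\Z m\otimes V$, so that $f=0$.

Now let $V=\tau W$ and apply the second leg of (\ref{invert}) to the first. By (\ref{R}), the component of $\langle f\rangle$ which has weight $\omega$ in $W$ is multiplied by
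$$
q^{-|\omega-\bar\omega|^2}z(-\omega)\,q^{2(\Lambda-\rho,\omega)}\cdot q^{|\omega|^2}\cdot q^{2(\rho,\omega)}q^{-C}.
$$
Since $\E=q^CZ$ and $\bar\omega=\Lambda'-\Lambda$, this is (\ref{eigen}).

The $a_\lambda$ are diagonalizable on $H\otimes V$, so its vacua are spanned by joint eigenvectors. Each of them generates an irreducible summand, and by injectivity at most $\dim V$ of them are independent. The orthogonal complement of these summands is regular and has no vacuum, so it is zero. Finally $m\otimes v_\lambda$ is a vacuum, because $|a_\rho|$ attains its norm on it. \qed

The finite sums of the $H(z,\Lambda)$ with fixed $z$ thus form a semisimple twist--braided module $C^*$--category. This is the {\it Vogan category} $\V_z$.

\begin{remark}{\rm
In \cite{DCNTY1} the Vogan picture is presented through a Drinfeld double twisted by $\nu$, in which the twist--braid is a product of two triangular matrices. We follow the formulation of \cite{DCM,DC}, where the product $Z$ is the basic object. The triangular factors are recovered by Gauss decomposition after the $a_\lambda$ have been inverted. This localization is the analogue of the stereographic chart of \cite{BCT}.}
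\end{remark}

\section{Traces and the Character Formula}
For $H=H(z,\Lambda)$ we define the numerator of the character as
$$
\Num(H)=\Pi^{-1}\sum_\beta\dim H_\beta\,e^{\Lambda-\beta}.
$$
The proof of the following lemma is given in the Appendix.

\begin{lemma}\label{verma}
$\Num(H)$ is a linear combination of the $e^{w\Lambda}$ with $w\in\W_K$.
\end{lemma}

To find the coefficients we compare the traces of the $a_\lambda$ with the invariant state.

\begin{proposition}\label{character}
If $H=H(z,\Lambda)$ exists, then $\Lambda\in E_z^+$ and
\begin{equation}\label{num}
\Num(H)=\sum_{w\in\W_K}\varepsilon(w)e^{w\Lambda}.
\end{equation}
The multiplicity of $H(z,\Lambda')$ in $H\otimes V$ is that of $N_{\Lambda'}$ in $N_\Lambda\otimes V$. Moreover $H(wz,w\Lambda)$ exists for every $w\in\W^\tau$ such that $w\Lambda\in E^+_{wz}$.
\end{proposition}
\pf Let $A$ be the image of $\Z$ in $C(U_q)\otimes B(H)$ under $\delta$, and let $\bar A$ be its closure. It is a quantum homogeneous space with central character $\chi=zq^{-2\Lambda}$. The Haar state of $C(U_q)$ is faithful and its counit is bounded \cite{NT1}. Hence $h$ is faithful on $\bar A$, and $H$ is a representation of $\bar A$. We choose a faithful representation $L$ of $\bar A$ which contains $H$.

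We first decompose $L$. By Proposition \ref{irreps} and the remark after it, the $a_\lambda$ with $\lambda\in P^\tau$ have finite joint spectrum on the vacua of $L$. Its points are the characters $\psi_j=z_jq^{-2(\Lambda_j-\rho)}$ of $P^\tau$ given by certain representations $H_j=H(z_j,\Lambda_j)$ with central character $\chi$. We may take $H$ to be one of them. Let $p_j$ be the projection on the vacua with eigenvalue $\psi_j$. If $x$ has degree $0$, then by (\ref{diag}) $p_jxp_j=\langle m_j,xm_j\rangle p_j$.

Choose homogeneous $x_1,\ldots,x_n\in\Z$ such that the $x_im_j$ form an orthonormal basis of $(H_j)_\beta$. We can give them the same degree, multiplying them by suitable $a_\mu$. Indeed $a_\mu$ is invertible on vacua and has degree $\mu-\tau\mu$, and every $\omega\in P$ with $\bar\omega=0$ is of this form. Then $p_jx_i^*x_kp_j=\delta_{ik}p_j$, and
$$
p_{j,\beta}=\sum_ix_ip_jx_i^*
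$$
is the projection on the eigenspace of $\overline{\Z p_jL}$ with eigenvalue $\psi_jq^{2\beta}$. These projections are mutually orthogonal. The complement of their ranges has no vacuum, so $a_\rho$ vanishes on it.

The joint spectrum of the $a_\lambda$, $\lambda\in P^+\cap P^\tau$, is therefore discrete where $a_\rho\ne0$, and the spectral projection at $\psi_j$ belongs to $\bar A$. It is the sum of $p_j$ and finitely many $p_{k,\beta}$ with $|\psi_k(\rho)|>|\psi_j(\rho)|$. By induction $p_j\in\bar A$, so that $h(p_j)>0$. From (\ref{kms}) we get $h(p_{j,\beta})=q^{2(\rho,\beta)}\dim(H_j)_\beta\,h(p_j)$. Thus, for $\tau$--invariant $\lambda\in\rho+P^+$,
\begin{equation}\label{trace}
h(a_\lambda)=\sum_j\frac{h(p_j)}{\psi_j(\rho)}\,\Tr_{H_j}(a_{\lambda+\rho}).
\end{equation}

Put $\mu=\lambda+\rho$. Up to a positive constant, $\dim_qV_\lambda=q^{-2(\rho,\mu)}\prod_{\alpha>0}(1-q^{2(\alpha,\mu)})$. By (\ref{moments}) and (\ref{trace}) there are constants $k_j>0$ with
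\begin{equation}\label{expansion}
\varphi_\chi(\mu)=\sum_jk_j\,z_j(\mu-\rho)\,\Num(H_j)(q^{-2\mu}),
\end{equation}
where $e^\gamma$ is evaluated as $q^{-2(\gamma,\mu)}$. The right side is an absolutely convergent series of characters of $P^\tau$, of which only finitely many have modulus at $\rho$ above a given positive number. Such expansions are unique, even if finitely many coefficients are allowed to be polynomials. To see this, replace $\mu$ by $\mu+n\rho$ in a vanishing expansion. If $r$ is the largest modulus at $\rho$ that occurs, the corresponding terms form an exponential polynomial in $n$ which is $o(r^n)$. It must vanish for every $\mu$, and so these terms are zero.

It follows that $\varphi_\chi$ is a combination of the $w\chi$ with constant coefficients. Being alternating and nonzero, it is a nonzero multiple of $\sum\varepsilon(w)\,w\chi$. In particular every character $w\chi$ occurs in (\ref{expansion}), and no reflection of $\W_K$ fixes $\Lambda$. Collecting the terms with phase $z$, we obtain for some constant $b$
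\begin{equation}\label{sum}
\sum_{z_j=z\ {\rm on}\ P^\tau}k_j\,\Num(H_j)=b\sum_{w\in\W_K}\varepsilon(w)e^{w\Lambda}.
\end{equation}

It remains to separate $H$ from the other summands. By Lemma \ref{verma}, $\Num(H)=\sum_{w\in\W_K}n_we^{w\Lambda}$ with $n_1=1$. Let $d$ be the number of positive roots of $K$. Evaluate (\ref{sum}) at $e^\gamma=e^{t(\gamma,\xi)}$, with $t>0$ and $\xi\in E$ strictly dominant. Every term on the left is positive, and the right side is $O(t^d)$ as $t\to0$. Hence $\sum n_we^{t(w\Lambda,\xi)}=O(t^d)$ for an open set of $\xi$, that is,
$$
\sum_{w\in\W_K}n_w\,f(w\Lambda)=0\qquad\hbox{for every polynomial $f$ of degree }<d.
$$
By Chevalley's theorem the $\W_K$--harmonic polynomials span the functions on the free orbit $\W_K\Lambda$. They have degree at most $d$, with only one dimension in degree $d$. So these conditions determine $n_w$ up to a scalar, and $n_w=\varepsilon(w)$. This proves (\ref{num}).

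Since $\Num(H)$ is supported in $\Lambda-\bar Q^+$, we get $0\ne(\Lambda,\beta^\vee)\beta\in\bar Q^+$ for each positive root $\beta$ of $K$. As $\beta$ is primitive, $\Lambda\in E_z^+$. The multiplicities in $H\otimes V$ follow by multiplying (\ref{num}) by the character of $V$ and using Weyl's formula for $\kk$.

Finally, let $w\Lambda\in E_{wz}^+$. Since $w\chi$ occurs in (\ref{expansion}), some $z_j$ agrees with $wz$ on $P^\tau$. By an automorphism from ii) we may assume $z_j=wz$. Then $\Lambda_j$ and $w\Lambda$ both lie in $E_{wz}^+$ and are conjugate under the stabilizer of $wz|_{P^\tau}$. Hence they are equal. \qed

In particular, inequivalent simple objects of $\V_z$ have different central characters.

\section{Comparison of the Three Pictures}
The next proposition answers Kostant's problem for the modules $H(z,\Lambda)$. We prove it in the Appendix.

\begin{proposition}\label{full}
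For $H=H(z,\Lambda)$, every intertwiner $H\otimes V\to H\otimes W$ is a tangle.
\end{proposition}

\begin{proposition}\label{universal}
Let $\M$ be a connected twist--braided module $C^*$--category with a simple object $X$. Then the corresponding algebra $A$ is spanned by the entries of $Z$, and it has an irreducible regular representation. If $H=H(z,\Lambda)$ has the central character of $X$, then $X\mapsto H$ extends to an equivalence, preserving the twist--braids, of $\M$ with the connected component of $H$ in $\V_z$.
\end{proposition}
\pf Let $A'\subset A$ be the image of $\Z$, and let $\M'$ be its module category. By Proposition \ref{state}, $A'$ has an irreducible representation with $a_\rho\ne0$. For any $H$ with the central character of $X$, the same proposition identifies $A'$ with the algebra built from $H$ in the proof of Proposition \ref{character}. So $H$ is a representation of $A'$.

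We obtain a $*$--functor $\M'\to\V_z$, $X\odot V\mapsto H\otimes V$, which preserves the action of $\C$ and the twist--braid. It is faithful: by duality it is enough to test $F:X\to X\odot V$, and then $F^*F$ is a scalar. It is full by Proposition \ref{full}. Thus $\M'$ is equivalent to the component of $H$, and its simple objects are separated by their central characters.

Now let $F:X\to X\odot V$ be a morphism of $\M$. By naturality of $\E$ it intertwines the $C_\lambda$. Its range therefore lies in the summand of $X\odot V$ on which they take the same values as on $X$. In $\M'$ this summand is a multiple of $X$, so its projection is $\sum F_iF_i^*$ with $F_i:X\to X\odot V$ in $\M'$. Then $F=\sum F_i(F_i^*F)$ belongs to $\M'$, because the $F_i^*F$ are scalars. Hence $A=A'$ and $\M=\M'$. \qed

\subsection*{The KZ category}
We recall what we need from \cite[\S3]{DCNTY1}, where the construction is based on \cite{En}. The finite dimensional unitary representations of $\kk$ form a ribbon $\nu$--braided module $C^*$--category over the Drinfeld category, with $N\odot V=N\otimes V$. The braid acts on a summand $N_{\Lambda'}$ of $N_\Lambda\otimes V$ by $q^{|\Lambda'|^2-|\Lambda|^2}$; the exponent is the difference of the Casimir eigenvalues of $\kk$.

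The Drinfeld category is unitarily equivalent to $\C$ as a braided tensor category, by an equivalence preserving highest weights \cite{KL,NT1}. It carries $\nu$ to an autoequivalence isomorphic to $\tau$, since a braided autoequivalence of $\C$ which fixes the simple objects is trivial \cite{NT2}. We call the resulting twist--braided category over $\C$ the {\it KZ category} of $\nu$.

\begin{proposition}\label{kz}
The representation $H(z,\Lambda)$ exists if and only if $\Lambda\in E_z^+$. The KZ category of $\nu=\Ad(z)\tau$ is equivalent to $\V_z$, and $N_\Lambda$ corresponds to $H(z,\Lambda)$.
\end{proposition}
\pf Consider a connected component of the KZ category. By tensoring with $V_{n\rho}$ we find in it an object $N_\Lambda$ with $\Lambda$ strictly dominant for $U$. Proposition \ref{universal} identifies it with some $H(z',\Lambda')$. By the last statement of Proposition \ref{character} we may take $\Lambda'$ dominant for $U$.

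For dominant $\lambda\in P^\tau$, let $g'_\lambda:V_\lambda\to\nu V_\lambda$ be the classical intertwiner fixing $v_\lambda$. In $\C$ it becomes $\kappa(\lambda)g_\lambda$ with $|\kappa(\lambda)|=1$. On $N_\Lambda\otimes V_\lambda$ the operator $\E g'_\lambda$ has exactly one eigenvalue of least modulus, namely $q^{|\Lambda+\lambda|^2-|\Lambda|^2}$. On $H(z',\Lambda')\otimes V_\lambda$, formula (\ref{eigen}) shows that $\kappa(\lambda)z'(-\lambda)q^{|\Lambda'+\lambda|^2-|\Lambda'|^2}$ is an eigenvalue of least modulus. Hence $\Lambda'=\Lambda$ and $\kappa(\lambda)=z'(\lambda)$.

Let $\alpha_i$ be a simple root fixed by $\tau$, with fundamental weight $\varpi_i$. The square of $V_{\varpi_i}$ contains $V_{2\varpi_i-\alpha_i}$ once. On this summand $g_{\varpi_i}\otimes g_{\varpi_i}$ is $g_{2\varpi_i-\alpha_i}$, while $g'_{\varpi_i}\otimes g'_{\varpi_i}$ is $z(\alpha_i)g'_{2\varpi_i-\alpha_i}$, with $z(\alpha_i)=\pm1$. Therefore $z'(\alpha_i)=z(\alpha_i)$. Both $z$ and $z'$ are trivial on every $\alpha+\tau\alpha$, so they agree on $Q^\tau$.

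Since $P^\tau/Q^\tau$ embeds in $P/Q$, we have $z'=c_0z\,t\tau(t)^{-1}$ with $c_0$ central. We remove $c_0$ by rescaling the twist--braid, and $t$ by ii). Thus $H(z,\Lambda)$ exists and corresponds to $N_\Lambda$. By the fusion rules, the simple objects in the components of $N_\Lambda$ and of $H(z,\Lambda)$ have the same set of labels. This proves existence for all of $E_z^+$, and the equivalence of the categories.

It remains to check that the equivalence preserves every label. Suppose it sends $N_\Gamma$ to $H(z,\Gamma')$. Comparing the least moduli of the eigenvalues of $\E g_\lambda$ on a strictly dominant $N_\Gamma$ as above, we get $\Gamma'\in\W^\tau\Gamma$ in that case. More generally, (\ref{eigen}) and connectedness give $|\Gamma'|=|\Gamma|$ for all $\Gamma$. So $\Lambda+\bar\lambda$, the unique label of largest norm in $N_\Lambda\otimes V_\lambda$, is preserved for every $\lambda\in P^+$. Any $\Gamma$ in the component satisfies $\Gamma+\bar\mu=\Lambda+\bar\lambda$ for suitable $\lambda,\mu\in P^+$. Then $H(z,\Gamma+\bar\mu)$ occurs in $H(z,\Gamma')\otimes V_\mu$, which forces $\Gamma'-\Gamma\in\bar Q^+$. The inverse equivalence gives $\Gamma-\Gamma'\in\bar Q^+$, and so $\Gamma'=\Gamma$. \qed

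\subsection*{The coisotropic subgroups}
Let $\theta$ be an involution in Satake position, and let $B$ be one of Letzter's $*$--coideals quantizing $U^\theta$. Let $\M_B$ be the category of summands of the restrictions $V|_B$, with the counit as simple object. We use three known facts.
\begin{itemize}
\item[a)] $\M_B$ has a twist--braid, for a suitable $\tau$, given by the universal $K$--matrix \cite{BK,Ko,DCNTY1}.
\item[b)] For the coideal without parameters, $\dim V^B=\dim V^{U^\theta}$ for every $V$ (\cite{Le2}; see \cite[\S4]{DCM} for real $q$).
\item[c)] In the Hermitian case the other coideals form a connected family. They and their twist--braids are obtained by evaluating the first legs of $\Delta(B)$ and of $\E$ on $*$--characters of the coideal without parameters \cite{DCNTY1}.
\end{itemize}

\begin{proposition}\label{coideal}
Let $\nu=\Ad(z)\tau$ be any conjugate of $\theta$ in Vogan position. Then $\M_B$ is equivalent to a connected component of $\V_z$, and the counit corresponds to an $H(z,\Lambda)$ with $\dim N_\Lambda=1$. In every type the quantum symmetric space is spanned by the entries of the matrices $u^V{\cal K}_V(u^{\tau V})^*$, where ${\cal K}$ is the universal $K$--matrix.
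\end{proposition}
\pf Proposition \ref{universal} gives the last statement, and it associates to $\M_B$ a pair $(\nu',N)$. We have to show that $\nu'$ is conjugate to $\theta$ and that $\dim N=1$. The passage to the prescribed $z$ then follows from (\ref{conj}) and Propositions \ref{character} and \ref{universal}.

Suppose first that $B$ has no parameters. Conjugate $\nu'$ to an involution $\theta'$ in Satake position, with fixed Lie algebra $\kk'$. By b) and the fusion rules,
\begin{equation}\label{count}
\dim\Hom_{\kk'}(\End N,V_\mu)=\dim V_\mu^{U^\theta}\qquad(\mu\in P^+).
\end{equation}
By the Cartan--Helgason theorem, the spherical weights of $\theta$ span its $(-1)$--eigenspace in $P\otimes\mathbb{R}$, and likewise for $\theta'$. By (\ref{count}) every $\theta'$--spherical weight is $\theta$--spherical.

Conversely, let $\mu$ be $\theta$--spherical. For each $n$ there is a nonzero $\kk'$--map $V_{n\mu}\to\End N$. It cannot kill $v_{n\mu}$, which is $\kk'$--cyclic by the Iwasawa decomposition. So the restriction of $n\mu$ to $\kk'\cap{\rm Lie}\,T$ is a weight of $\End N$ for all $n$, and $\theta'\mu=-\mu$. Thus $\theta$ and $\theta'$ have the same Satake diagram and are conjugate. Now (\ref{count}) says that the traceless part of $\End N$ occurs in no $V_\mu$. Since it is a representation of $U^{\theta'}$, it is zero.

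Along the family in c) the central character varies continuously. But $z|_{P^\tau}$ ranges over a finite set, and the numbers $(\Lambda,\beta^\vee)$ are integers. Hence the class of $\nu'$ and $\dim N$ are constant. \qed

In the Hermitian case $N_\Lambda$ is a character of the centre of $\kk$ depending on Letzter's parameter; we do not compute this dependence.

By Propositions \ref{unique}, \ref{state} and \ref{universal}, two pairs $(\M,X)$ are equivalent exactly when their central characters agree up to a central element of $U$. This is condition (\ref{conj}). The question of Section 3 therefore has a positive answer, which we record together with the results above.

\begin{proposition}\label{main}
Let $0<q<1$. The equivalence classes of connected ribbon $\tau$--braided module $C^*$--categories over $\C$ with a chosen simple object correspond bijectively to the $U$--conjugacy classes of pairs $(\nu,N)$. Here $\nu$ is an automorphism in the inner class of $\tau$ with $\nu^2=1$, and $N$ is a finite dimensional irreducible unitary representation of the Lie algebra of $U^\nu$. The category of $(\nu,N)$ has the classical fusion rules, and it is a component of the Vogan category of every Vogan form of $\nu$. Letzter's coisotropic subgroups correspond to pairs with $\dim N=1$.
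\end{proposition}

\bigskip
\noindent{\large\bf Appendix.} {\bf Proof of Lemma \ref{verma} and Proposition \ref{full}}

\medskip
\noindent
Both proofs move the highest weight by tensoring $H=H(z,\Lambda)$ with highest weight modules of the quantized enveloping algebra.

\medskip
\noindent{\it Proof of Lemma \ref{verma}.} Consider the $\Z$--modules, not necessarily unitary, on which the $a_\lambda$ are diagonalizable with eigenvalues $z(\lambda)q^{-2(\gamma-\rho,\lambda)}$, $\gamma\in\Lambda-\bar Q^+$, of finite multiplicity. Lemma \ref{vacuum} applies to the projection on the part where $(\rho,\gamma)$ is largest. It shows that in a simple module this part is a line, with label $\Lambda'$ say. The module is determined by $\Lambda'$ and has central character $zq^{-2\Lambda'}$; we call it $L(\Lambda')$. In particular $\Z m=L(\Lambda)$.

For $\Lambda'\in\Lambda-\bar Q^+$ choose $\eta\in Q$ with $\Lambda'=\Lambda+\bar\eta$. Let $M_\eta$ be the usual Verma module, with highest vector $v_\eta$. The formula in iii) makes $\Z m\otimes M_\eta$ a $\Z$--module. Let $M(\Lambda')$ be the submodule generated by $m\otimes v_\eta$.

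The estimate of Proposition \ref{irreps} uses only (\ref{column}), so the character of $M(\Lambda')$ is at most $e^{\Lambda'}\Pi$. On the other hand, for a weight vector $w\in W$, (\ref{diag}) shows that $m^*R_{21}Z_2R_{12}^\tau(m\otimes v_\eta\otimes w)$ is a nonzero multiple of $R_{21}(v_\eta\otimes w)$. As $W$ and $w$ vary, the first legs of these vectors span $M_\eta$, because $\Q^{-1}R$ is the canonical element of a nondegenerate pairing between the two nilpotent halves of the quantized enveloping algebra. Hence the character of $M(\Lambda')$ is exactly $e^{\Lambda'}\Pi$.

The simple subquotients of $M(\Lambda')$ have its central character. They are therefore $L(\Lambda')$, once, and modules $L(\Lambda'')$ with $\Lambda''\in\W_K\Lambda'$ strictly below $\Lambda'$. Inverting this finite unitriangular system of characters gives the lemma. \qed

For Proposition \ref{full} we first treat highest weights far from the walls. Put $H_n=H(z,\Lambda+n\rho)$.

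\begin{lemma}\label{deep}
Fix $V$. For large $n$, every intertwiner $H_n\to H_n\otimes V$ is a tangle.
\end{lemma}
\pf By Proposition \ref{tensor} it is enough to show that the expectation values of tangles span the sum of the weight spaces of $V$ with $\bar\omega=0$. Let $v$ be a vector of such a weight. Write $\omega=\tau\lambda-\lambda$ with $\lambda$ sufficiently dominant, and put $W=V_{-\lambda}$. Take a weight basis $w_i$ of $W$ with $w_0=v_{-\lambda}$, and the dual basis $w^i$ of $(\tau W)^*\simeq V_{\tau\lambda}$. By $(*)$ there is an intertwiner $t:W\otimes(\tau W)^*\to V$ with $t(w_0\otimes w^0)=v$.

By (\ref{diag}), the tangle $t(Z_W\otimes1)\sum w_i\otimes w^i$ has on $H_n$ the expectation value
$$
\sum_i\gamma_i\,q^{2n(\rho,\wt w_i)}\,t(w_i\otimes w^i),
$$
where the constants $\gamma_i$ are nonzero and independent of $n$. Divided by its coefficient for $i=0$, this vector tends to $v$ as $n\to\infty$. Letting $v$ run through a basis proves the claim. \qed

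\noindent{\it Proof of Proposition \ref{full}.} By duality it is enough to consider intertwiners $f:H\to H\otimes V$. They form a finite dimensional Hilbert space with inner product $g^*f$. We assume that $f$ is orthogonal to all tangles and show that $f=0$.

Let $Y=V_{n\rho}$, and let $e:H_n\to H\otimes Y$ be the isometric intertwiner sending the vacuum to $m\otimes v_{n\rho}$. The summand $H_n$ has multiplicity one. By Proposition \ref{character} no other summand has its central character. So $ee^*$ is a polynomial in the $C_\lambda$ acting on $H\otimes Y$; it is a tangle, and it is central in $\End(H\otimes Y)$. With the braiding $\check R:V\otimes Y\to Y\otimes V$, put
$$
f_n=(e^*\otimes1)(1\otimes\check R)(f\otimes1)e:H_n\to H_n\otimes V.
$$
Between highest vectors of $Y$ only $\Q$ contributes, so $\langle f_n\rangle=q^{n\rho}\langle f\rangle=\langle f\rangle$.

For large $n$, $f_n$ is a tangle by Lemma \ref{deep}. By naturality, $(e\otimes1)f_ne^*$ is the same tangle evaluated on $H\otimes Y$ and multiplied by $ee^*$. Hence
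$$
G=ef_n^*(e^*\otimes1)(1\otimes\check R):H\otimes V\otimes Y\to H\otimes Y
$$
is a tangle on $H$, and so is $\tr_Y(G)$. The endomorphism $G(f\otimes1)$ has range in $eH_n$ and commutes with $ee^*$. It therefore equals $G(f\otimes1)ee^*=\|f_n\|^2ee^*$. By the assumption on $f$,
$$
0=\tr_Y(G)f=\tr_Y\big(G(f\otimes1)\big)=\|f_n\|^2\,\tr_Y(ee^*).
$$
The last factor is strictly positive, so $f_n=0$. Then $\langle f\rangle=0$, and $f=0$ by Proposition \ref{tensor}. \qed

\end{document}
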